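\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\usepackage{mathtools}
\usepackage{cite}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ST}{\,:\,}
\newcommand{\bd}{\partial\kern+1pt}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}

\title{Nearest Neighbors in the Hilbert Metric and in All Metrics with Convex Balls}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Nearest Neighbors in Metrics with Convex Balls}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Computational geometry}
\keywords{Hilbert metric, nearest neighbor searching, average distortion, expanders}

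\hideLIPIcs
\nolinenumbers

\begin{document}

\maketitle

\begin{abstract}
Every convex body carries a Hilbert metric. Voronoi diagrams and Delaunay triangulations are available for this metric in the plane, but the bodies met in applications, such as the set of quantum states, have high dimension and need not be polytopes. We show that $n$ points in the Hilbert geometry of any convex body in $\RE^d$ can be preprocessed to answer nearest neighbor queries within a factor of $O(\eps^{-2}\log d)$. Up to factors polynomial in $d$, $1/\eps$, and the input precision, our randomized structure has size and construction time $n^{1+\eps}$ and query time $\log n$. The result holds for every metric on a convex subset of $\RE^d$ whose balls are convex and full dimensional. We also extend Naor's average John theorem from norms to all of these metrics: the square root of the metric embeds into Euclidean space with quadratic average distortion $O(\sqrt{\log d})$, which is optimal. Consequently, an expander embeds with constant distortion into such a metric only if the dimension is polynomial in its number of vertices.
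\end{abstract}

\section{Introduction}

The Hilbert metric~\cite{hilbert} turns the interior of a convex body $\Omega \subset \RE^d$ into a metric space (see Section~\ref{sec:prelim}). The resulting geometries vary widely. An ellipsoid gives hyperbolic space, a simplex gives a normed space~\cite{harpe}, and in a general body the shape of a ball changes with both its center and its radius. The metric has been used for approximating convex bodies~\cite{abdelkader}, for clustering probability vectors and correlation matrices~\cite{nielsensun}, and for comparing quantum states~\cite{reeb}. In the last two applications the dimension is large.

Work on proximity problems in this metric has concentrated on the plane. For a convex $m$-gon, Gezalyan and Mount~\cite{voronoi} constructed the Voronoi diagram of $n$ sites, and Gezalyan, Kim, Lopez, Skora, Stefankovic, and Mount~\cite{delaunay} constructed the Delaunay triangulation in $O(n(\log n + \log^3 m))$ expected time. In high dimensions, Acharya, Gezalyan, and Mount~\cite{classifiers} gave classification algorithms for polytopes that run in time polynomial in the number of facets. The geometry of a polytope with $m$ facets embeds isometrically into $\ell_\infty^{m^2}$, so Indyk's structure~\cite{indyk} finds $O(\log\log m)$-approximate nearest neighbors at a cost polynomial in $m$. This does not help when $\Omega$ is curved or has exponentially many facets. For general bodies, we know of no earlier structure of polynomial size that has query time polynomial in $d$ and sublinear in $n$, with an approximation factor depending only on $d$.

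The closest earlier results concern norms. Naor~\cite{naor17,naor21} proved the \emph{average John theorem}, which says that the square root of the metric of any $d$-dimensional normed space embeds into Euclidean space with quadratic average distortion $O(\sqrt{\log d})$. From the underlying spectral inequality, Andoni, Naor, Nikolov, Razenshteyn, and Waingarten obtained $O(\eps^{-2}\log d)$-approximate near neighbor searching for all norms in the cell-probe model, with $n^{1+\eps}\poly(d)$ space and $n^{\eps}\poly(d)$ probes~\cite{annrw1}. They later achieved approximation $d^{o(1)}$ with efficient queries~\cite{annrw2}. Both constructions take time exponential in $d$. Kush, Nikolov, and Tang~\cite{knt} and Andoni and Cheikhi~\cite{cheikhi} showed that efficiently computable average distortion embeddings lead to efficient structures. These results on norms do not transfer to Hilbert geometries by a bi-Lipschitz embedding. Even the hyperbolic plane contains arbitrarily large sets of nearly equidistant points, so it has no such embedding into any finite-dimensional normed space.

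In this paper, we show that a logarithmic factor is achievable in every Hilbert geometry. The only geometric property we need is that balls are convex and have nonempty interior, and we call such metrics \emph{ball-convex}. We assume no translation invariance, homogeneity, curvature bound, or doubling bound. Given $n$ sites in a ball-convex metric, we construct a randomized tree that finds $O(\eps^{-2}\log d)$-approximate nearest neighbors (Theorem~\ref{thm:main}). It has size $O(d^8 n^{1+\eps}/\eps)$, it is built in time $n^{1+\eps}\poly(d,L,1/\eps)$, and a query takes time $\poly(d,L,1/\eps)\log n$, where $L$ plays the role of the bit length of the sites. In the Hilbert case the body is accessed only by ray shooting (Corollary~\ref{cor:hilbert}). We have not tried to optimize the polynomial factors.

We also prove the average John theorem for all ball-convex metrics (Theorem~\ref{thm:john}). Its bound is optimal already for the Hilbert geometry of the simplex. It implies that Naor's lower bound on the dimension needed to embed an expander is a consequence of the convexity of balls alone (Corollary~\ref{cor:expander}).

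Both theorems come from one construction. After a projective transformation, we represent a point $q$ by the Euclidean projection of a fixed vector onto the cone over a metric ball around $q$. Balls around nearby points are nested once their radii are adjusted slightly, so their projections are close whenever the length of the projection changes slowly with the radius. To find such a radius, we choose one vector from the cone of each site, subject to a prescribed mean, so as to minimize the variance. In a suitable position this minimum drops by only a factor of $\poly(d)$ until most of the balls reach a common point. Among $O(\log d)$ equally spaced radii there is therefore one at which it hardly drops at all.

\section{Preliminaries} \label{sec:prelim}

\subsection{The Hilbert Metric and Ball-Convex Metrics}

Throughout, $d \ge 2$, $k = d+1$, and $\|\cdot\|$ is the Euclidean norm. For a metric $\dist$ on a set $X$, we write $B(x,r)$ for the closed ball with center $x$ and radius $r$. Given a finite set $P \subset X$ of \emph{sites}, a site is an \emph{$\alpha$-approximate nearest neighbor} of $q \in X$ if its distance from $q$ is at most $\alpha \min_{p \in P}\dist(q,p)$.

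\begin{definition}[Hilbert metric]
Let $p \ne q$ be interior points of a convex body $\Omega$, and let the line through them meet $\bd\Omega$ at $p'$ beyond $p$ and at $q'$ beyond $q$. Set $d_\Omega(p,p) = 0$ and
\[
    d_\Omega(p,q) ~=~ \frac12 \ln\left(1 + \frac{\|p-q\|}{\|p-p'\|}\right) + \frac12 \ln\left(1 + \frac{\|p-q\|}{\|q-q'\|}\right).
\]
\end{definition}

\begin{definition}[Ball-convex metric]
A metric on a convex set $X \subseteq \RE^d$ is \emph{ball-convex} if each ball of positive radius is a convex set with nonempty interior in $\RE^d$.
\end{definition}

It is classical that $d_\Omega$ is a ball-convex metric on $\interior(\Omega)$~\cite{harpe}. Other examples are norms, the Thompson metric of a proper convex cone, and the Kobayashi metric of a bounded convex domain~\cite{abate}. The Hellinger, Bures, and Wasserstein metrics on finite-dimensional state spaces are also ball-convex, because a power of each is a continuous convex function.

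\subsection{The Model of Computation} \label{sec:model}

We use a real RAM that can evaluate square roots and exponentials and sample uniform and Gaussian variables. A \emph{distance oracle} returns $\dist(x,y)$ or reports that one of the points lies outside $X$. As usual in convex optimization, we also need interior points. We say that $P$ has \emph{precision} $L \ge 1$ if we are given numbers $0 < \delta \le \Delta$ and a second oracle such that:
\begin{itemize}
\item The distance between any two distinct sites lies in $[\delta,\Delta]$.
\item For any $x \in X$ within distance $2\Delta$ of a site, the oracle returns a point $o(x)$ with $\|o(x)\| \le 2^L$ such that $B(x,\delta/10)$ contains the Euclidean ball of radius $2^{-L}$ about $o(x)$.
\end{itemize}
Each oracle call counts as one step. Nothing is assumed about the location of the queries.

\begin{lemma} \label{lem:precision}
Let $\Omega$ lie in the Euclidean unit ball, and let the sites be at Euclidean distance at least $2^{-\ell}$ from each other and from $\bd\Omega$, where $\ell \ge 1$. Then they have precision $O(\ell)$ for $d_\Omega$, and each oracle call reduces to $O(1)$ ray-shooting queries in $\Omega$.
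\end{lemma}

\begin{proof}
Let $\dep(x)$ be the Euclidean distance from $x$ to $\bd\Omega$. Chords have length at most $2$, so
\[
    \frac{\|x-y\|}{4} ~\le~ d_\Omega(x,y) ~\le~ \ln\left(1 + \frac{\|x-y\|}{\min(\dep(x),\dep(y))}\right).
\]
We may thus take $\delta = 2^{-\ell-2}$ and $\Delta = \ell+2$. If $y'$ is the boundary point beyond $y$ on the ray from $x$, the concavity of $\dep$ gives $\dep(y) \ge \dep(x)\|y-y'\|/\|x-y'\| \ge e^{-2d_\Omega(x,y)}\dep(x)$. Hence any $x$ within distance $2\Delta$ of a site has $\dep(x) \ge 2^{-O(\ell)}$. By the upper bound above, $B(x,\delta/10)$ contains the Euclidean ball of radius $\delta\dep(x)/20$ about $o(x) = x$. Membership in $\interior(\Omega)$ is tested by shooting a ray from a site, and a distance needs two more rays.
\end{proof}

We will use the following form of the ellipsoid method.

\begin{lemma}[Gr\"otschel, Lov\'asz, and Schrijver~{\cite[Theorem~4.3.13]{gls}}] \label{lem:gls}
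Let $Q \subset \RE^k$ be a convex body that contains a known ball of radius $2^{-M}$, lies within distance $2^M$ of the origin, and has a membership oracle (which may err on $\bd Q$). Let $f$ be a convex function that is $2^M$-Lipschitz near $Q$ and has an oracle evaluating it to any requested accuracy. A point within distance $2^{-M}$ of $Q$ at which $f \le \min_Q f + 2^{-M}$ can be found deterministically with $\poly(k,M)$ operations and oracle calls, each involving $\poly(k,M)$ bits of accuracy.
\end{lemma}

\subsection{Cones and Projections}

For $x \in \RE^d$ let $\hat x = (x,1) \in \RE^k$. Fix an invertible $k \times k$ matrix $T$, to be chosen later. For a nonempty convex set $K \subseteq \RE^d$, let $C(K)$ be the closure of the convex cone $\{\lambda T\hat x \ST \lambda \ge 0,\ x \in K\}$. Let $\Pi_K z$ denote the Euclidean projection of $z \in \RE^k$ onto $C(K)$. The map $\Pi_K$ is continuous and positively homogeneous, and it satisfies the standard relations
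\begin{equation} \label{eq:moreau}
    \ang{z, \Pi_K z} = \|\Pi_K z\|^2 \qquad\text{and}\qquad \ang{z,x} \le \ang{\Pi_K z, x} \quad\text{for all } x \in C(K).
\end{equation}
In particular, $\|z\|^2 = \|\Pi_K z\|^2 + \|z - \Pi_K z\|^2$.

\begin{lemma} \label{lem:proj}
Let $K^- \subseteq K \subseteq K^+$ be nonempty convex sets, and let $z \in \RE^k$.
\begin{enumerate}
\item[$(i)$] For all $x \in C(K)$, we have $2\ang{z,x} - \|x\|^2 \le \|\Pi_K z\|^2 - \|x - \Pi_K z\|^2$.
\item[$(ii)$] $\|\Pi_{K^+} z - \Pi_K z\|^2 \le \|\Pi_{K^+} z\|^2 - \|\Pi_{K^-} z\|^2$.
\item[$(iii)$] The function $z \mapsto \|\Pi_K z\|^2$ is convex and differentiable, with gradient $2\,\Pi_K z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the inequality in \eqref{eq:moreau} after expanding the square. Applying it to $K^+$ with $x = \Pi_K z$ gives $\|\Pi_{K^+} z - \Pi_K z\|^2 \le \|\Pi_{K^+} z\|^2 - \|\Pi_K z\|^2$. This shows that the length of the projection is monotone under inclusion, and (ii) follows. By (i), $\|\Pi_K z\|^2$ is the maximum over $x \in C(K)$ of the affine functions $2\ang{z,x} - \|x\|^2$, attained at $x = \Pi_K z$. It is therefore convex and has the continuous subgradient $2\,\Pi_K z$, which gives (iii).
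\end{proof}

\section{Chains of Convex Sets} \label{sec:chains}

This section contains the geometric core of the paper, and it involves no metric. Let $\mu$ be a probability measure on a finite set $P$, possibly vanishing on some elements. We write $\EE_p$ for the average over $p \sim \mu$, and for vectors $g_p$ we put $\Var(g) = \EE_p\|g_p\|^2 - \|\EE_p g_p\|^2$. The triangle inequality in $L_2(\mu)$ gives
\begin{equation} \label{eq:var}
    \sqrt{\Var(g')} ~\ge~ \sqrt{\Var(g)} - \sqrt{\EE_p\|g_p - g'_p\|^2}.
\end{equation}
Each $p \in P$ comes with a \emph{seed}, which is a set of $k$ affinely independent points $x_{p,1},\dots,x_{p,k}$ in $\RE^d$.

\subsection{Positioning the Seeds} \label{sec:position}

We choose $T$ so that the seeds point in well-spread directions. Define the random unit vector $u = T\hat x_{p,i}/\|T\hat x_{p,i}\|$, where $p \sim \mu$ and $i$ is uniform in $\{1,\dots,k\}$, and let $b = 1/(8k)$. The next lemma is a weak form of Forster's radial isotropic position~\cite{forster}. We prove it with the customary potential function (see, e.g.,~\cite{aks}). Because each seed lifts to a basis, the usual degenerate cases do not occur.

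\begin{lemma} \label{lem:position}
There is an invertible $T$ such that $\EE\ang{u,v}^2 \ge b$ for all unit vectors $v$. If each seed has the form $\{o, o + 2^{-L}e_1, \dots, o + 2^{-L}e_d\}$ with $\|o\| \le 2^L$, then $T$ can be computed in time $|P|\poly(d,L)$, and its singular values lie in $[1, 2^{O(dL)}]$.
\end{lemma}

\begin{proof}
Let $\Psi(T) = \EE\ln\|T\hat x_{p,i}\| - \frac1k\ln|\det T|$. Hadamard's inequality, applied to each seed, gives the finite lower bound $\Psi(T) \ge \frac1k\,\EE_p\ln|\det(\hat x_{p,1},\dots,\hat x_{p,k})|$. Start from $T = I$. As long as some unit vector $v$ has $\EE\ang{u,v}^2 < b$, replace $T$ by $(I + vv^{\top})T$. This doubles the determinant and multiplies $\|T\hat x_{p,i}\|^2$ by $1 + 3\ang{u,v}^2$. So $\Psi$ changes by at most $3b/2 - (\ln 2)/k < -1/(2k)$, and the process ends.

For seeds of the stated form, $\Psi(I) \le O(L)$ and $\Psi \ge -L\ln 2$, so there are $O(dL)$ steps. Each step finds $v$, or shows that none exists, by symmetric Gaussian elimination on $\EE[uu^\top] - bI$. The singular values of each factor $I + vv^\top$ lie in $[1,2]$.
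\end{proof}

Fix this $T$ and let $y_0 = \EE u$. Since $y_0$ is a nonnegative combination of the vectors $T\hat x_{p,i}$, it is a positive multiple of $T\hat c$ for a point $c$ in the convex hull of the seeds. We call $c$ the \emph{center}, and we call the $2k$ vectors $y_0 \pm (b/2)e_i$ the \emph{targets}.

\begin{definition}[Chain]
A \emph{chain} of length $N$ assigns to each $p \in P$ convex sets $K_0(p) \subseteq K_1(p) \subseteq \dots \subseteq K_N(p)$ in $\RE^d$, where $K_0(p)$ contains the seed of $p$. It \emph{avoids the center} if $\mu\{p \ST c \notin K_N(p)\} \ge 1/4$.
\end{definition}

The next lemma says that every vector near a target is an average of short vectors from the smallest cones, while some target is far from many of the largest cones. Let $\varphi = 2^{-11}k^{-4}$.

\begin{lemma} \label{lem:targets}
Consider a chain that avoids the center.
\begin{enumerate}
\item[$(i)$] For each target $y$ and each vector $h$ with $\|h\| \le b/2$, there are vectors $w_p \in C(K_0(p))$ with $\|w_p\| \le 2$ and $\EE_p w_p = y + h$.
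\item[$(ii)$] Some target $y$ satisfies $\EE_p\|y - \Pi_{K_N(p)}y\|^2 \ge \varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $S = \EE[uu^\top]$ and $v = S^{-1}(y + h - y_0)$. The eigenvalues of $S$ are at least $b$ and $\|y + h - y_0\| \le b$, so $\|v\| \le 1$. Let $w_p$ be the expectation of $(1 + \ang{u,v})u$ given $p$. The coefficient $1 + \ang{u,v}$ lies in $[0,2]$, so $w_p \in C(K_0(p))$ and $\|w_p\| \le 2$. Also, $\EE_p w_p = y_0 + Sv = y + h$.

For (ii), suppose that $c \notin K_N(p)$. Then $y_0$ lies outside the convex cone whose closure is $C(K_N(p))$. So there is a unit vector $v$ with $\ang{v,x} \le 0 \le \ang{v,y_0}$ for all $x \in C(K_N(p))$. Some coordinate of $v$ has absolute value at least $1/\sqrt k$. Hence some target $y$ has $\ang{v,y} \ge b/(2\sqrt k)$, and it is at least this far from $C(K_N(p))$. One of the $2k$ targets does this for a set of elements $p$ of measure at least $1/(8k)$. For that target the average is at least $\frac{1}{8k}\cdot\frac{b^2}{4k} = \varphi$.
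\end{proof}

\subsection{Stable Levels}

Given a chain, a \emph{level} $j \in \{1,\dots,N\}$, and a vector $z$, define
\begin{equation} \label{eq:gr}
    g_p = \Pi_{K_j(p)}z \qquad\text{and}\qquad r_p = \Big(\|\Pi_{K_j(p)}z\|^2 - \|\Pi_{K_{j-1}(p)}z\|^2\Big)^{1/2}.
\end{equation}
By Lemma~\ref{lem:proj}(ii), every convex set $K$ satisfies
\begin{equation} \label{eq:sandwich}
    K_{j-1}(p) \subseteq K \subseteq K_j(p) \quad\Longrightarrow\quad \|\Pi_K z - g_p\| \le r_p.
\end{equation}
We want the radii $r_p$ to be small compared with the spread of the vectors $g_p$. To find a good $z$, we maximize the following concave function, where $y$ is a target and $0 \le j \le N$:
\[
    H_{y,j}(z) ~=~ 2\ang{z,y} - \|y\|^2 - \EE_p\|\Pi_{K_j(p)}z\|^2 .
\]
This is the Lagrangian dual of choosing one vector from each cone $C(K_j(p))$ so that the mean is $y$ and the variance is least. For $0 < \eta \le 1$, let
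\[
    N(\eta) = \left\lceil \frac{16}{\eta}\ln\frac{4}{\varphi}\right\rceil = O\left(\frac{\log d}{\eta}\right) \qquad\text{and}\qquad \sigma = 2^{-23}k^{-6}.
\]

\begin{lemma} \label{lem:stable}
For each chain of length $N(\eta)$ that avoids the center, there are a target $y$ and a level $j$ with the following property. The function $H_{y,j}$ attains its maximum within distance $32k$ of the origin. If $H_{y,j}(z') \ge \max H_{y,j} - \eta\varphi/8$, then $z' \ne 0$, and the unit vector $z = z'/\|z'\|$ satisfies
\[
    \Var(g) \ge \sigma \qquad\text{and}\qquad \EE_p\, r_p^2 \le \eta\Var(g).
\]
\end{lemma}

\begin{proof}
Take $y$ from Lemma~\ref{lem:targets}(ii), and write $H_j = H_{y,j}$ and $N = N(\eta)$. Given $z \ne 0$, apply Lemma~\ref{lem:targets}(i) with $h = (b/2)z/\|z\|$. Lemma~\ref{lem:proj}(i) with $x = w_p$ gives $\EE_p\|\Pi_{K_j(p)}z\|^2 \ge 2\ang{z,y+h} - 4$. Therefore
\begin{equation} \label{eq:coercive}
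    H_j(z) ~\le~ 4 - b\|z\| \qquad\text{for all $z$ and all $j$}.
\end{equation}
So $H_j$ attains a maximum $\Phi_j \le 4$. Projections grow in length along the chain, so $\Phi_j$ is nonincreasing in $j$. Moreover,
\[
    \Phi_N ~\ge~ H_N(y) ~=~ \EE_p\|y - \Pi_{K_N(p)}y\|^2 ~\ge~ \varphi.
\]
Since $(1+\eta/8)^N \ge 4/\varphi$, some level $j$ has $\Phi_{j-1} \le (1+\eta/8)\Phi_j$. Fix this $j$.

Let $z^*$ maximize $H_j$, and put $g^*_p = \Pi_{K_j(p)}z^*$. The gradient vanishes at $z^*$, so $\EE_p g^*_p = y$ by Lemma~\ref{lem:proj}(iii). By \eqref{eq:moreau} we get $\EE_p\|g_p^*\|^2 = \ang{z^*,y}$, and hence
\[
    \Phi_j ~=~ \EE_p\|g^*_p\|^2 - \|y\|^2 ~=~ \Var(g^*).
\]

Now let $H_j(z') \ge \Phi_j - \eta\varphi/8$. This value is positive, so $z' \ne 0$, and $\|z'\| \le 4/b = 32k$ by \eqref{eq:coercive}. In particular, $\|z^*\| \le 32k$. Define $g'_p$ and $r'_p$ from $z'$ as in \eqref{eq:gr}. Averaging Lemma~\ref{lem:proj}(i) for the vector $z'$ with $x = g^*_p$, we obtain
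\[
    \EE_p\|g'_p - g^*_p\|^2 ~\le~ \EE_p\|g'_p\|^2 + \EE_p\|g^*_p\|^2 - 2\ang{z',y} ~=~ \Phi_j - H_j(z') ~\le~ \Phi_j/8.
\]
By \eqref{eq:var}, $\Var(g') \ge \Phi_j/4 \ge \varphi/4$. On the other hand,
\[
    \EE_p (r'_p)^2 ~=~ H_{j-1}(z') - H_j(z') ~\le~ \Phi_{j-1} - \Phi_j + \frac{\eta\varphi}{8} ~\le~ \frac{\eta\,\Phi_j}{4} ~\le~ \eta\Var(g').
\]
Normalizing $z'$ divides both sides by $\|z'\|^2$, and it leaves a variance of at least $\varphi/(4(32k)^2) = \sigma$.
\end{proof}

\section{Computing Splitters} \label{sec:splitters}

We return to a ball-convex metric on $X$ and sites of precision $L$. In this section we compute the object that each node of our search tree uses to divide its sites. Here $P$ is any subset of the input sites, and $\mu$ is a probability measure on it. Let $V_0 = 2^{-11}\sigma$.

\begin{definition}[Splitter]
An \emph{$(\alpha,\eta)$-splitter} for $\mu$ consists of a \emph{pivot} $p_0 \in P$, a map $F\colon X \to \RE^k$, and for each $p \in P$ a vector $\bar g_p \in \RE^k$ and a radius $\bar r_p > 0$, such that:
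\begin{description}
\item[(S1)] For all $q \in X$ and $p \in P$, either $\dist(q,p_0) \le \alpha\dist(q,p)$ or $\|F(q) - \bar g_p\| \le \bar r_p$.
\item[(S2)] $\EE_p\bar g_p = 0$, and $\|\bar g_p\| \le 1/8$ and $\bar r_p \le 1/8$ for all $p$.
\item[(S3)] The variance $V = \EE_p\|\bar g_p\|^2$ satisfies $V \ge V_0$ and $\EE_p\,\bar r_p^{\,2} \le \eta V$.
\end{description}
\end{definition}

Condition (S1) refers to no particular scale of distances. This will let us search for nearest neighbors directly, without a reduction to fixed-radius queries. We first show how to compute the projections.

\begin{lemma} \label{lem:compute-proj}
Let the singular values of $T$ lie in $[1,2^{O(dL)}]$. Let $B = B(x,r)$, where $x$ is within distance $2\Delta$ of a site and $r \ge \delta/10$. For any unit vector $z$ and any $0 < \xi < 1/2$, the vector $\Pi_B z$ can be computed deterministically with error at most $\xi$ in time $\poly(d,L,\log(1/\xi))$.
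\end{lemma}

\begin{proof}
The projection minimizes $\|z - w\|^2$ over the body $Q = \{w \in C(B) \ST \|w\| \le 2\}$. Because $B$ contains the Euclidean ball of radius $2^{-L}$ about $o(x)$, the body $Q$ contains a ball of radius $2^{-O(dL)}$ about the unit vector in the direction of $T(o(x),1)$. Apart from boundary points, $w$ belongs to $C(B)$ exactly when $T^{-1}w = \lambda(x',1)$ with $\lambda > 0$ and $x' \in B$. This takes one call to the distance oracle. We apply Lemma~\ref{lem:gls} with $M = O(dL + \log(1/\xi))$. For $w \in Q$, Lemma~\ref{lem:proj}(i) gives $\|w - \Pi_B z\|^2 \le \|z-w\|^2 - \|z - \Pi_B z\|^2$, so the point returned is within $O(2^{-M/2})$ of the projection.
\end{proof}

\begin{lemma} \label{lem:splitter}
Suppose that $\mu(p) \le 1/2$ for all $p$, and let $0 < \eta \le 1$. An $(\alpha,\eta)$-splitter with $\alpha = 1 + 40N(\eta/3)$ can be computed in time $|P|\poly(d,L,1/\eta)$. Its map $F$ is described by $O(d^2)$ numbers and can be evaluated deterministically in time $\poly(d,L,1/\eta)$.
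\end{lemma}

\begin{proof}
Give each site $p$ the seed $\{o(p), o(p) + 2^{-L}e_1, \dots, o(p) + 2^{-L}e_d\}$, which lies in $B(p,\delta/10)$. Compute $T$ and the center $c \in X$ as in Section~\ref{sec:position}. Let the pivot $p_0$ be a site of $P$ nearest to $c$. With $N = N(\eta/3)$, define
\[
    \rho(x) = \dist(x,p_0) + \delta, \qquad t_j = \frac{1}{10} + \frac{j}{10N}, \qquad K_j(p) = B\big(p,\,t_j\rho(p)\big).
\]
These balls form a chain. For $p \ne p_0$ we have $\rho(p) \le 2\dist(p,p_0) \le 4\dist(p,c)$. Since $t_N = 1/5$, it follows that $c \notin K_N(p)$. As $\mu(p_0) \le 1/2$, the chain avoids the center.

\subparagraph{The exact map.} Fix a level $j$ and a unit vector $z$, and let $g_p$ and $r_p$ be as in \eqref{eq:gr}. With $t = (t_{j-1} + t_j)/2$, define
\[
    F_0(q) ~=~ \Pi_{B(q,\,t\rho(q))}\,z \qquad\text{if } \dist(q,p_0) \le 2\Delta,
\]
and let $F_0(q) = 0$ otherwise. Suppose that $\dist(q,p_0) > \alpha\dist(q,p)$. The triangle inequality gives
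\[
    \dist(q,p) ~<~ \frac{\dist(p,p_0)}{40N} ~\le~ \frac{\rho(p)}{40N},
\]
and in particular $\dist(q,p_0) \le 2\Delta$. The function $\rho$ is $1$-Lipschitz, so
\[
    \dist(q,p) + |t\rho(q) - t\rho(p)| ~\le~ \frac{\rho(p)}{20N} ~=~ (t_j - t)\rho(p) ~=~ (t - t_{j-1})\rho(p).
\]
Hence $K_{j-1}(p) \subseteq B(q,t\rho(q)) \subseteq K_j(p)$, and \eqref{eq:sandwich} gives $\|F_0(q) - g_p\| \le r_p$.

\subparagraph{Rounding.} Let $\xi = \frac{1}{10}\sqrt{\eta\sigma/3}$. Let $\tilde F(q)$ and $\tilde g_p$ be the approximations of $F_0(q)$ and $g_p$ with error $\xi$ given by Lemma~\ref{lem:compute-proj}. Using projections whose error is a small multiple of $\xi^2$, compute a number $\tilde r_p \in [r_p + 2\xi, r_p + 3\xi]$. With $\tilde g = \EE_p\tilde g_p$, set
\[
    F = (\tilde F - \tilde g)/32, \qquad \bar g_p = (\tilde g_p - \tilde g)/32, \qquad \bar r_p = \tilde r_p/32.
\]
We call this the \emph{candidate} of $(j,z)$. Every candidate satisfies (S1). It also satisfies (S2), because $\|g_p\| \le 1$ and $r_p \le 1$. Suppose in addition that $\Var(g) \ge \sigma$ and $\EE_p r_p^2 \le (\eta/3)\Var(g)$. Then \eqref{eq:var} and the triangle inequality give
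\[
    \sqrt{\Var((\tilde g_p)_{p})} \ge 0.9\sqrt{\Var(g)} \qquad\text{and}\qquad \sqrt{\EE_p\,\tilde r_p^{\,2}} \le 1.3\sqrt{(\eta/3)\Var(g)}.
\]
Since $0.9^2/32^2 \ge 2^{-11}$ and $(1.3/0.9)^2 \le 3$, the candidate satisfies (S3).

\subparagraph{Finding a good candidate.} For each of the $2kN$ pairs $(y,j)$, maximize $H_{y,j}$ over the ball of radius $32k$ with additive error $\eta\varphi/24$. Lemma~\ref{lem:gls} applies because $H_{y,j}$ is concave, is $O(k)$-Lipschitz near this ball, and can be evaluated with $|P|$ projections by Lemma~\ref{lem:compute-proj} and homogeneity. If the resulting vector $z'$ is nonzero, form the candidate of $(j,z'/\|z'\|)$ and test (S3). By Lemma~\ref{lem:stable}, some candidate passes. Its map is determined by $T$, $z$, $t$, $p_0$, and $\tilde g$.
\end{proof}

\section{Building the Search Tree} \label{sec:tree}

We now assemble splitters into a data structure. Data-dependent random cuts were used for norms in~\cite{annrw1,knt}. As in Indyk's tree~\cite{indyk}, a query follows a single path, and a site may be stored on both sides of a cut. We control this duplication by giving each copy of a site a weight.

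\subsection{Random Cuts}

Consider a splitter. A \emph{cut} consists of a standard Gaussian vector $\gamma \in \RE^k$ and an independent threshold $\theta \in [-1,1]$ with density $|\theta|$. (This density is borrowed from the proof of Cheeger's inequality.) Let $a_p = \ang{\gamma,\bar g_p}$. A site $p$ lies on the \emph{positive side} if $a_p > \theta$, and a query $q$ lies on the positive side if $\ang{\gamma,F(q)} > \theta$. Otherwise they lie on the \emph{negative side}. Put
\[
    s_p = \bar r_p(\|\bar g_p\| + \bar r_p) \qquad\text{and}\qquad \beta_p = \exp(-|a_p - \theta|/\bar r_p).
\]
Each site receives two \emph{multipliers} $\lambda_p^+$ and $\lambda_p^-$, one for each side. The multiplier is $1 + 9s_p$ on the site's own side and $(1 + 9s_p)\beta_p$ on the opposite side. The first lemma below will show that a site keeps its weight on the side of a nearby query, and the second that the total weight is divided efficiently.

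\begin{lemma} \label{lem:cut-query}
Suppose that $\|F(q) - \bar g_p\| \le \bar r_p$, and let $\lambda$ be the multiplier of $p$ on the side of $q$. Then $\EE[1/\lambda] \le 1$.
\end{lemma}

\begin{proof}
Let $U = |\ang{\gamma, F(q) - \bar g_p}|$. Given $\gamma$, the cut separates $p$ from $q$ with probability at most $(|a_p| + U)U$, and if it does, then $1/\beta_p \le e^{U/\bar r_p}$. We have $U \le \bar r_p|Z|$ for a standard Gaussian $Z$, and $\EE[Z^2e^{2|Z|}] \le 2\,\EE[Z^2e^{2Z}] = 10e^2 < 81$. By the Cauchy--Schwarz inequality,
\[
    (1 + 9s_p)\,\EE[1/\lambda] ~\le~ 1 + \EE\big[(|a_p| + U)\cdot Ue^{U/\bar r_p}\big] ~\le~ 1 + (\|\bar g_p\| + \bar r_p)\cdot 9\bar r_p ~=~ 1 + 9s_p. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:cut-mass}
Let $0 < \eps \le 1$ and $\eta = (\eps/1000)^2$, and let $m_\pm = \EE_p\lambda_p^\pm$. Over the choice of the cut,
\[
    \EE\big[m_+^{1+\eps} + m_-^{1+\eps}\big] ~\le~ 1 - \eps V/8.
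\]
\end{lemma}

\begin{proof}
Let $m$ be the measure of the sites on the positive side. Fix two sites $p$ and $p'$. If $a_p$ and $a_{p'}$ lie in $[-1,1]$, then $\theta$ separates them with probability at least $(a_p - a_{p'})^2/4$. By (S2) and Chebyshev's inequality, one of them lies outside $[-1,1]$ with probability at most $1/32$. By the Cauchy--Schwarz inequality, this event contributes at most $\sqrt{3/32}\,\|\bar g_p - \bar g_{p'}\|^2$ to $\EE(a_p - a_{p'})^2 = \|\bar g_p - \bar g_{p'}\|^2$. So $p$ and $p'$ are separated with probability at least $\|\bar g_p - \bar g_{p'}\|^2/8$. Averaging over pairs gives
\[
    \EE[2m(1-m)] ~\ge~ V/4.
\]

Next we bound the weight that the multipliers add. Given $\gamma$, the expectation of $\beta_p$ is at most $\int_\RE |\theta|e^{-|a_p - \theta|/\bar r_p}\,d\theta \le 2\bar r_p(|a_p| + \bar r_p)$. Hence $\EE\beta_p \le 2s_p$. By (S2), $1 + 9s_p \le 2$, so $\lambda_p^+ + \lambda_p^- - 1 \le 9s_p + 2\beta_p$. By (S3) and the Cauchy--Schwarz inequality, $\EE_p s_p \le 2\sqrt\eta\,V$. Therefore
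\[
    \EE[m_+ + m_- - 1] ~\le~ 13\,\EE_p s_p ~\le~ 26\sqrt\eta\,V.
\]

We have $m \le m_+ \le 2$ and $1 - m \le m_- \le 2$, and the derivative of $x^{1+\eps}$ is at most $4$ on $[0,2]$. Also, $x^{1+\eps} \le x - \eps x(1-x)$ on $[0,1]$ by the concavity of $x^\eps$. Thus
\[
    m_+^{1+\eps} + m_-^{1+\eps} ~\le~ 1 - 2\eps m(1-m) + 4(m_+ + m_- - 1).
\]
The expectation of the right side is at most $1 - \eps V/4 + 104\sqrt\eta\,V \le 1 - \eps V/8$.
\end{proof}

\subsection{Construction and Queries}

Fix $0 < \eps \le 1$, let $\eta = (\eps/1000)^2$, and let $\alpha = O(\eps^{-2}\log d)$ be as in Lemma~\ref{lem:splitter}. The tree is built by Algorithm~\ref{alg:build}, starting with all $n$ sites at weight $1$. A copy of a site is discarded when its weight falls below $1/4$. Each node removes its pivot, so the recursion is finite. Once built, a node retains only its pivot and, if it has them, its map $F$ and its cut.

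\begin{algorithm}[htbp]
\caption{Builds the search tree for sites $P$ with weights $w$} \label{alg:build}
\begin{algorithmic}
\Procedure{Build}{$P, w$}
    \State Discard from $P$ all sites with $w_p < 1/4$
    \If{$P = \emptyset$} \Return null
    \EndIf
    \State $W \gets \sum_{p \in P} w_p$; \quad $\mu(p) \gets w_p/W$ for each $p \in P$
    \If{some site $p_0$ has $\mu(p_0) > 1/2$} \Comment{Unary node}
        \State \Return a node with pivot $p_0$ and child \Call{Build}{$P \setminus \{p_0\}, w$}
    \Else \Comment{Binary node}
        \State Compute an $(\alpha,\eta)$-splitter for $\mu$, with pivot $p_0$ \Comment{Lemma~\ref{lem:splitter}}
        \State Draw a cut, and set $w^\pm_p \gets \lambda_p^\pm w_p$ for each $p \in P$
        \State $v^+ \gets$ \Call{Build}{$P \setminus \{p_0\}, w^+$}
        \State $v^- \gets$ \Call{Build}{$P \setminus \{p_0\}, w^-$}
        \State \Return a node with pivot $p_0$ and children $v^+$ and $v^-$
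    \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

A query $q$ descends from the root. At a unary node it moves to the only child, and at a binary node it moves to the child on its side of the cut. When it reaches null, it reports the closest of the pivots it has seen.

\begin{lemma} \label{lem:correct}
For each $q \in X$, the reported site is an $\alpha$-approximate nearest neighbor of $q$ with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $p$ be a site nearest to $q$. Reveal the cuts along the path of $q$ one at a time. Stop with success at the first node whose pivot satisfies $\dist(q,p_0) \le \alpha\dist(q,p)$. Stop with failure if, before this, the weight that $p$ receives for the next node is below $1/4$.

At any node where we have not stopped, $p$ is present and is not the pivot. If the node is unary, the weight of $p$ is unchanged. If it is binary, (S1) gives $\|F(q) - \bar g_p\| \le \bar r_p$, and Lemma~\ref{lem:cut-query} applies. So $1/w_p$ is a nonnegative supermartingale with initial value $1$. The path has at most $n$ nodes and cannot end while $p$ is present, so the process stops. Failure means that the final value exceeds $4$, which has probability at most $1/4$.
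\end{proof}

\begin{lemma} \label{lem:size}
Let $\kappa = \eps V_0/8$. The expected total number of copies of sites in the nodes at depth $i$ is at most $16(1-\kappa)^i n^{1+\eps}$.
\end{lemma}

\begin{proof}
Assign the potential $W^{1+\eps}$ to a node of total weight $W$. The children of a binary node have weights at most $m_+W$ and $m_-W$. By Lemma~\ref{lem:cut-mass}, their expected total potential is at most $(1-\kappa)W^{1+\eps}$. The same holds at a unary node, whose child has weight at most $W/2$. So the expected potential at depth $i$ is at most $(1-\kappa)^i n^{1+\eps}$. All weights in a node are at least $1/4$, so the node holds at most $4W \le 16W^{1+\eps}$ sites.
\end{proof}

We abandon the construction, and answer all queries with an arbitrary site, if the number of copies exceeds $384\,n^{1+\eps}/\kappa$ or if a node appears at depth $\lceil\kappa^{-1}\ln(384\,n^{1+\eps})\rceil$. By Lemma~\ref{lem:size} and Markov's inequality, each of these events has probability at most $1/24$. Together with Lemma~\ref{lem:correct}, a query fails with probability at most $1/4 + 1/12 = 1/3$. Since $1/\kappa = O(d^6/\eps)$, the tree has $O(d^6n^{1+\eps}/\eps)$ nodes and depth $O((d^6/\eps)\log n)$. By Lemma~\ref{lem:splitter}, each node stores $O(d^2)$ numbers, costs $\poly(d,L,1/\eps)$ time per copy to build, and costs $\poly(d,L,1/\eps)$ time to visit. We have proved the following.

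\begin{theorem} \label{thm:main}
Let $P$ be a set of $n \ge 2$ sites of precision $L$ in a ball-convex metric on $X \subseteq \RE^d$, and let $0 < \eps \le 1$. In time $n^{1+\eps}\poly(d,L,1/\eps)$, a randomized algorithm builds a structure of size $O(d^8n^{1+\eps}/\eps)$ that answers queries in time $\poly(d,L,1/\eps)\log n$. For each fixed $q \in X$, the answer is an $O(\eps^{-2}\log d)$-approximate nearest neighbor of $q$ with probability at least $2/3$.
\end{theorem}

Reporting the best answer from $s$ independent trees lowers the failure probability to $3^{-s}$. Lemma~\ref{lem:precision} now gives the result for the Hilbert metric.

\begin{corollary} \label{cor:hilbert}
Let $\Omega$ be any convex body in the unit ball of $\RE^d$, given by a ray-shooting oracle. Let $P \subset \interior(\Omega)$ consist of $n \ge 2$ sites at Euclidean distance at least $2^{-L}$ from each other and from $\bd\Omega$, where $L \ge 1$. Then the conclusions of Theorem~\ref{thm:main} hold for the Hilbert metric of $\Omega$.
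\end{corollary}

\section{Average Distortion and Expanders} \label{sec:john}

In this section we extend the average John theorem to ball-convex metrics. No oracles or precision bounds are needed. Let $\mu$ be a probability measure with finite support $P \subset X$. The main case is the one in which $\mu$ is \emph{$R$-dispersed} for some $R > 0$, meaning that every ball of radius $R$ in $X$ has measure less than $1/2$. Let $N = N(1/9)$ and $\tau = R/(2N)$.

Lemma~\ref{lem:stable} falls short of an embedding in two ways. It concerns a single scale, and its variance may come from a small fraction of the sites. We remove the first defect by averaging over radii and the second by a minimax argument. Consider pairs $(G,\omega)$, where $G$ maps $P$ into some $\RE^M$ and $\omega\colon P \to [0,\infty)$. Call such a pair \emph{admissible} if:
\begin{description}
\item[(A1)] $\|G(p) - G(p')\|^2 \le 24\,\omega(p)\dist(p,p')/\tau$ whenever $\dist(p,p') \le \tau/3$.
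\item[(A2)] Each coordinate of $G$ vanishes on a set of $\mu$-measure at least $3/8$.
\end{description}
Its \emph{surplus} is the function $h(p) = \|G(p)\|^2 - \omega(p)$. Let $\mathcal{W}$ be the set of probability measures $\nu$ on $P$ with $\nu \le \frac43\mu$.

\begin{lemma} \label{lem:surplus}
If $\mu$ is $R$-dispersed, then for each $\nu \in \mathcal{W}$ some admissible pair has $\EE_\nu h > 0$.
\end{lemma}

\begin{proof}
Choose a seed in each ball $B(p,R/2)$, and take $T$ and the center $c \in X$ for the measure $\nu$. Let $t_j = R/2 + j\tau$ and $K_j(p) = B(p,t_j)$. Since $t_N = R$ and $\nu(B(c,R)) < 2/3$, this chain avoids the center. Lemma~\ref{lem:stable} gives $j$ and $z$ with $\Var_\nu(g) > 0$ and $\EE_\nu r_p^2 \le \Var_\nu(g)/9$.

Let $I$ be the middle third of $[t_{j-1},t_j]$, with the uniform probability measure. Define $G_0(p) \in L_2(I;\RE^k)$ by $G_0(p)(t) = \Pi_{B(p,t)}z$, and let $\omega(p) = r_p^2$. The function $\psi_p(t) = \|\Pi_{B(p,t)}z\|^2$ is nondecreasing, so by Lemma~\ref{lem:proj}(ii), $G_0(p)$ is continuous outside a countable set and hence measurable. By \eqref{eq:sandwich}, $G_0(p)$ is within distance $r_p$ of the constant function $g_p$. So \eqref{eq:var} gives
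\[
    \Var_\nu(G_0) ~\ge~ \tfrac49\Var_\nu(g) ~>~ \EE_\nu\,\omega.
\]

Let $s = \dist(p,p') \le \tau/3$ and $t \in I$. Both $B(p,t)$ and $B(p',t)$ are nested between $B(p,t-s)$ and $B(p,t+s)$. Applying Lemma~\ref{lem:proj}(ii) twice,
\[
    \|G_0(p) - G_0(p')\|^2 ~\le~ \frac{3}{\tau}\int_I 4\big(\psi_p(t+s) - \psi_p(t-s)\big)\,dt ~\le~ \frac{24\,s\,r_p^2}{\tau}.
\]
For the last step, the integral of $\psi_p(t+s) - \psi_p(t-s)$ is the difference of the integrals of $\psi_p$ over two intervals of length $2s$. Both lie in $[t_{j-1},t_j]$, where $\psi_p$ varies by $r_p^2$.

The finitely many vectors $G_0(p)$ span a Euclidean space, in which we choose orthonormal coordinates. Replace each coordinate function $f$ by the positive part and the negative part of $f - m$, where $m$ is a $\nu$-median of $f$. Call the resulting map $G$. No distance increases, so (A1) holds. Each new coordinate vanishes on a set of $\nu$-measure at least $1/2$, and so of $\mu$-measure at least $3/8$. Finally, $\EE_\nu\|G(p)\|^2 \ge \Var_\nu(G_0) > \EE_\nu\,\omega$.
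\end{proof}

We will need Minty's extension theorem~\cite{minty}: if a map $f$ from a subset of any metric space into a Euclidean space satisfies $\|f(x) - f(y)\|^2 \le A\dist(x,y)$, then it extends to the whole space with the same constant $A$. Below, $\EE_{p,p'}$ is the average over two independent samples from $\mu$.

\begin{lemma} \label{lem:dispersed}
If $\mu$ is $R$-dispersed, there is a map $f$ from $X$ into a Euclidean space with $\|f(x) - f(y)\|^2 \le 768\dist(x,y)/\tau$ for all $x,y \in X$, and with $\EE_{p,p'}\|f(p) - f(p')\|^2 \ge 1/16$.
\end{lemma}

\begin{proof}
If the pairs $(G_i,\omega_i)$ are admissible and $\lambda_i \ge 0$, then $(\bigoplus_i\sqrt{\lambda_i}\,G_i,\ \sum_i\lambda_i\omega_i)$ is admissible. So the surpluses form a convex cone. By Lemma~\ref{lem:surplus} and the compactness of $\mathcal{W}$, there are finitely many surpluses $h_i$ with $\min_{\nu\in\mathcal{W}}\max_i\EE_\nu h_i > 0$. By the minimax theorem, a single admissible pair $(G,\omega)$ has $\EE_\nu h > 0$ for all $\nu \in \mathcal{W}$.

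Let $h_0$ be the least value with $\mu\{h \le h_0\} \ge 3/4$, so that $\mu\{h \ge h_0\} \ge 1/4$. Conditioning $\mu$ on $\{h \le h_0\}$ gives a measure $\nu \in \mathcal{W}$. Hence $h_0 > 0$, and after rescaling the pair we may assume that $h_0 = 1$. Under $\nu$ the function $1 - h$ is nonnegative and has mean below $1$, so $\mu\{h < -7\} \le \nu\{h < -7\} \le 1/8$. Let $Q = \{p \in P \ST h(p) \ge -7\}$. For $p \in Q$, put
\[
    m_p = \max(1,\|G(p)\|) \qquad\text{and}\qquad f(p) = G(p)/m_p.
\]
On $Q$ we have $\omega(p) \le \|G(p)\|^2 + 7 \le 8m_p^2$. Since $\|f(p')\| \le 1$, we also have
\[
    \|f(p) - f(p')\| ~\le~ \frac{\|G(p) - G(p')\| + |m_p - m_{p'}|}{m_p} ~\le~ \frac{2\|G(p) - G(p')\|}{m_p}.
\]
By (A1), $\|f(p) - f(p')\|^2 \le 768\dist(p,p')/\tau$ for $p,p' \in Q$ with $\dist(p,p') \le \tau/3$. The same bound holds for the other pairs in $Q$, because the left side is at most $4$. Extend $f$ to $X$ by Minty's theorem.

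By (A2), each coordinate $f_i$ vanishes on a subset of $Q$ of measure at least $3/8 - 1/8 = 1/4$. So $\EE_{p,p'}(f_i(p) - f_i(p'))^2 \ge \frac14\EE_p f_i(p)^2$. Sum this over $i$. Since $\|f\| = 1$ on the set $\{h \ge 1\}$, whose measure is at least $1/4$, the total is at least $1/16$.
\end{proof}

\begin{theorem} \label{thm:john}
There is an absolute constant $C$ with the following property. For every ball-convex metric on $X \subseteq \RE^d$ and every finitely supported probability measure $\mu$ on $X$, there is a map $f$ from $X$ into a Euclidean space such that
\[
    \|f(x) - f(y)\|^2 \le C\log d\cdot\dist(x,y) \quad\text{for all } x,y \in X,
\]
and $\EE_{p,p'}\|f(p) - f(p')\|^2 \ge \EE_{p,p'}\dist(p,p')$.
\end{theorem}

\begin{proof}
Let $D = \EE_{p,p'}\dist(p,p')$, which we may assume is positive, and let $R = D/4$. If $\mu$ is $R$-dispersed, multiply the map of Lemma~\ref{lem:dispersed} by $4\sqrt D$. This suffices because $D/\tau = 8N = O(\log d)$.

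Otherwise some ball $B(x_0,R)$ has measure at least $1/2$. Let $f(x) = 2\sqrt{\max(0,\dist(x,x_0) - R)}$. Then $|f(x) - f(y)|^2 \le 4\dist(x,y)$. The function $f$ vanishes on the ball, and $\EE_p\dist(p,x_0) \ge D/2$. Therefore
\[
    \EE_{p,p'}|f(p) - f(p')|^2 ~\ge~ 2\mu(B(x_0,R))\,\EE_p f(p)^2 ~\ge~ 4(D/2 - R) ~=~ D. \qedhere
\]
\end{proof}

In the terminology of~\cite{naor21}, the metric $\sqrt{\dist}$ embeds into Euclidean space with quadratic average distortion $O(\sqrt{\log d})$. A bound for expanders follows in the same way as it does there for norms.

\begin{corollary} \label{cor:expander}
Consider a connected regular graph with vertices $1,\dots,n$ and edge set $E$, and let $\lambda_2$ be the second largest eigenvalue of its normalized adjacency matrix. Any points $x_1,\dots,x_n$ in a ball-convex metric on $X \subseteq \RE^d$ satisfy
\[
    \frac{1}{n^2}\sum_{i,j}\dist(x_i,x_j) ~\le~ \frac{C\log d}{1-\lambda_2}\cdot\frac{1}{|E|}\sum_{\{i,j\}\in E}\dist(x_i,x_j).
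\]
In particular, if the graph embeds into $X$ with distortion $A$, then $d \ge n^{c_0/A}$, where $c_0 > 0$ depends only on the degree and on $1 - \lambda_2$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:john} to the distribution of $x_i$ for a uniformly random $i$. By the variational characterization of $\lambda_2$, the average of $\|f(x_i) - f(x_j)\|^2$ over all pairs is at most $1/(1-\lambda_2)$ times its average over the edges. This gives the inequality. In a graph of bounded degree, the average distance between two vertices is at least a constant multiple of $\log n$. So an embedding with distortion $A$ forces $\log n = O(A\log d)$.
\end{proof}

The factor $\log d$ in Theorem~\ref{thm:john} and Corollary~\ref{cor:expander} cannot be improved, even for Hilbert geometries. In the probability simplex, the Hilbert distance between $a$ and $a'$ is $\frac12\big(\max_i\ln(a_i/a'_i) - \min_i\ln(a_i/a'_i)\big)$~\cite{harpe}. Sending $x \in \ell_\infty^n$ to the probability vector proportional to $(e^{x_1},e^{-x_1},\dots,e^{x_n},e^{-x_n})$ is therefore an isometry. Every $n$-point metric lies isometrically in $\ell_\infty^n$, and so a bounded-degree expander on $n$ vertices lies isometrically in a Hilbert geometry of dimension $d = 2n-1$. Its edges have length $1$, while its average distance is $\Theta(\log d)$.

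\begin{thebibliography}{99}

\bibitem{abate}
M.~Abate. \emph{Iteration Theory of Holomorphic Maps on Taut Manifolds}. Mediterranean Press, 1989.

\bibitem{abdelkader}
A.~Abdelkader and D.~M. Mount. Convex approximation and the Hilbert geometry. arXiv:2607.28885.

\bibitem{classifiers}
A.~Acharya, A.~H. Gezalyan, and D.~M. Mount. Classifiers in high dimensional Hilbert metrics. arXiv:2601.13410, 2026.

\bibitem{cheikhi}
A.~Andoni and D.~Cheikhi. From average embeddings to nearest neighbor search. arXiv:2105.05761, 2021.

\bibitem{annrw1}
A.~Andoni, A.~Naor, A.~Nikolov, I.~Razenshteyn, and E.~Waingarten. Data-dependent hashing via nonlinear spectral gaps. In \emph{Proc.\ 50th STOC}, 2018.

\bibitem{annrw2}
A.~Andoni, A.~Naor, A.~Nikolov, I.~Razenshteyn, and E.~Waingarten. H\"older homeomorphisms and approximate nearest neighbors. In \emph{Proc.\ 59th FOCS}, 2018.

\bibitem{aks}
S.~Artstein-Avidan, H.~Kaplan, and M.~Sharir. On radial isotropic position: Theory and algorithms. Preprint, 2020.

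\bibitem{harpe}
P.~de~la Harpe. On Hilbert's metric for simplices. In \emph{Geometric Group Theory, Vol.~1}, pages 97--119. Cambridge University Press, 1993.

\bibitem{forster}
J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J.\ Comput.\ Syst.\ Sci.}, 65(4):612--625, 2002.

\bibitem{delaunay}
A.~H. Gezalyan, S.~H. Kim, C.~Lopez, D.~Skora, Z.~Stefankovic, and D.~M. Mount. Delaunay triangulations in the Hilbert metric. arXiv:2312.05987, 2023.

\bibitem{voronoi}
A.~H. Gezalyan and D.~M. Mount. Voronoi diagrams in the Hilbert metric. arXiv:2112.03056, 2021.

\bibitem{gls}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{hilbert}
D.~Hilbert. Ueber die gerade Linie als k\"urzeste Verbindung zweier Punkte. \emph{Math.\ Ann.}, 46:91--96, 1895.

\bibitem{indyk}
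P.~Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. \emph{J.\ Comput.\ Syst.\ Sci.}, 63(4):627--638, 2001.

\bibitem{knt}
D.~Kush, A.~Nikolov, and H.~Tang. Near neighbor search via efficient average distortion embeddings. In \emph{Proc.\ 37th SoCG}, pages 50:1--50:14, 2021.

\bibitem{minty}
G.~J. Minty. On the extension of Lipschitz, Lipschitz-H\"older continuous, and monotone functions. \emph{Bull.\ Amer.\ Math.\ Soc.}, 76:334--339, 1970.

\bibitem{naor17}
A.~Naor. A spectral gap precludes low-dimensional embeddings. In \emph{Proc.\ 33rd SoCG}, 2017. arXiv:1611.08861.

\bibitem{naor21}
A.~Naor. An average John theorem. \emph{Geom.\ Topol.}, 25, 2021. arXiv:1905.01280.

\bibitem{nielsensun}
F.~Nielsen and K.~Sun. Clustering in Hilbert's projective geometry: The case studies of the probability simplex and the elliptope of correlation matrices. In \emph{Geometric Structures of Information}. Springer, 2019.

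\bibitem{reeb}
D.~Reeb, M.~J. Kastoryano, and M.~M. Wolf. Hilbert's projective metric in quantum information theory. \emph{J.\ Math.\ Phys.}, 52:082201, 2011.

\end{thebibliography}

\end{document}
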